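\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{\bf The free boundary of non-variational \\ elliptic equations with high order singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\tr}{\mathrm{tr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We describe the free boundary of arbitrary nonnegative solutions of $u^\alpha|Du|^\beta\Delta u=f$, with $0<\alpha<1$ and $\beta\ge0$, and of its $p$-Laplacian counterpart. No minimality, stability or flatness is assumed. Outside a set of Hausdorff dimension strictly less than $n-1$, every free boundary point has a unique blow-up, which is one-dimensional. The one-sided points form a $C^{1,\theta}$ hypersurface. The two-sided points form a closed set that lies locally in a single $C^{1,\theta}$ hypersurface, with universal estimates. For $\Delta u=fu^{-\alpha}$ the exceptional set has dimension at most $n-2$, which is sharp.
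\end{abstract}

\section{Introduction}

Singular absorption terms appear in models of catalysis, of quenching and of the rupture of thin films. Solutions are nonnegative, and the equation breaks down on a zero set that is not known in advance. One wants to know how a solution grows away from this set, and what the set looks like. This paper addresses the second question for
\begin{equation}\label{model}
u^\alpha|Du|^\beta\Delta u=f(x)\chi_{\{u>0\}},\qquad 0<\alpha<1,\quad\beta\ge0,
\end{equation}
and for a family of equations that also contains $\Delta_pu=fu^{-\alpha}$, $p\ge2$.

\medskip

When $\beta=0$, \eqref{model} is the Euler--Lagrange equation of the Alt--Phillips functional. The free boundary of a minimizer has finite $\mathcal H^{n-1}$ measure \cite{P}, its flat part is regular \cite{AP}, and a monotonicity formula \cite{W} controls the rest. For the $p$-Dirichlet energy, the regularity of minimizers was obtained in \cite{LQT}, and the finite measure and rectifiability of their free boundaries in \cite{ATU,Ty}.

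\medskip

When $\beta>0$, \eqref{model} has no energy. Teixeira \cite{T} proposed to study it through limits of positive solutions, and identified their growth rate at the free boundary,
\begin{equation}\label{gamma}
\gamma=\frac{2+\beta}{1+\alpha+\beta}.
\end{equation}
Minimal solutions of fully nonlinear singular equations were studied in \cite{AT}. De Silva and Savin \cite{DS} developed a viscosity theory for $\Delta w=h(Dw)/w$ with $h\in C^1$, which includes \eqref{model} for $\beta=0$ and constant $f$. They proved a Hausdorff measure bound and the regularity of flat free boundaries. Zahl \cite{Z} recently proved that flat free boundaries are smooth for non-convex fully nonlinear operators, when $\beta=0$ and $\alpha<1/3$.

These flatness theorems concern points where $u$ resembles the half-space solution $c(x\cdot e)_+^\gamma$. The limiting solutions of \cite{T} have no such points, because their zero sets have empty interior. Their basic model is the \emph{two-plane solution} $c|x\cdot e|^\gamma$. Near it the free boundary could have many sheets, necks or holes, and there is no comparison principle because $u^{-\alpha}$ is decreasing. In the Bernoulli problem, the analogous points were shown to be rectifiable by Kriventsov and Weiss \cite{KW}, using a frequency formula. In the obstacle problem they form the top stratum of the singular set, whose analysis \cite{C,FS,SY} relies on convexity together with monotonicity formulas or comparison.

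\medskip

We prove a structure theorem for the whole free boundary of every solution. The main point is the analysis of two-plane points, which to our knowledge is new even for $\Delta u=u^{-\alpha}$. In place of a monotonicity formula we use the \emph{instability} of the two-plane solution. When $\alpha>0$, the two halves of a solution near it cannot overlap. The gap between them is then a nonnegative solution of a linear equation, and it grows under rescaling. If a solution stays near the two-plane solution at all scales, the gap must be negligible, and the flatness improves. A Hopf-type lemma then shows that a solution which is nearly two-plane at one scale is nearly two-plane at all larger scales, up to a universal radius. This last step is in the spirit of White's multiplicity one theorem for mean convex flows \cite{Wh}.

\medskip

The remaining ingredients adapt known ideas. Section \ref{s3} proves a gradient bound of Modica type \cite{M} by the Ishii--Lions method \cite{IL}, which was also the tool of \cite{T}. Section \ref{s4} follows De Silva's improvement of flatness \cite{D}. The use of $u^{1/\gamma}$ as a subsolution in Section \ref{s6} goes back to \cite{P,AP}. For the Laplacian with $\beta=0$ and constant $f$, the gradient bound, the one-sided regularity and the measure bound are in \cite{DS}. We include proofs because our equation is quasilinear, depends on $x$, and degenerates at critical points.

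\section{Hypotheses and main results}

Fix $n\ge2$, $0<\alpha<1$, $\beta\ge0$ and $1<p<\infty$, with $p=2$ if $\beta=0$. Put $\lambda=1/(p-1)$ and
$$
\A u=\tr\big(A(Du)D^2u\big),\qquad A(q)=\lambda I+(1-\lambda)\frac{q\otimes q}{|q|^2}.
$$
Thus $\A=\Delta$ for $p=2$, and $\Delta_pu=(p-1)|Du|^{p-2}\A u$. We assume that $c_0\le f\le c_0^{-1}$ and $f\in C^{0,\sigma}$, where without loss of generality $\sigma\le1/2$.

\begin{definition}\label{def}
A bounded function $0\le u\in C(B_1)$ is a \emph{solution} if
\begin{equation}\label{eq}
u^\alpha|Du|^\beta\A u=f\quad\text{in }\{u>0\}
\end{equation}
in the viscosity sense, and $u(x)=o(|x-x_0|)$ at every point $x_0$ of the free boundary $\Gamma=\partial\{u>0\}\cap B_1$.
\end{definition}

For $p\ge2$ and $\beta=p-2$, this includes the nonnegative minimizers of $\int|Du|^p+u^{1-\alpha}$, which are $C^1$ by \cite{LQT}. A constant is \emph{universal} if it depends only on $n,p,\alpha,\beta,c_0,\sigma,[f]_{C^{0,\sigma}}$ and $\|u\|_\infty$. We write
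$$
a=\gamma-1,\qquad g=K^{2+\beta}=\frac{f}{a\gamma^{1+\beta}},\qquad w=u^{1/\gamma},\qquad w_{x_0,r}(x)=\frac{w(x_0+rx)}{rK(x_0)}.
$$
A \emph{blow-up} at $x_0\in\Gamma$ is a locally uniform limit of $w_{x_0,r_j}$ with $r_j\to0$. Let $\Reg$ be the set of points at which some blow-up has the form $(x\cdot e)_+$ with $|e|=1$. Let $\Sigma_2$ be the set of points at which some blow-up has the form $|x\cdot e|$. Let $\Sigma_0$ be the rest of $\Gamma$.

\begin{theorem}\label{main}
There are universal $\theta,\delta_*,r_0,C>0$ such that the following hold in $B_{1/2}$ for every solution $u$.
\begin{enumerate}
\item[(i)] $\Reg$ is open in $\Gamma$. Near each of its points $\Gamma$ is a $C^{1,\theta}$ graph, and $u>0$ exactly on one side.
\item[(ii)] $\Sigma_2$ is closed. At each $x_0\in\Sigma_2$ there is a unique blow-up $|x\cdot e_{x_0}|$, and
\begin{equation}\label{cusp}
w(x)\ge K(x_0)\,|(x-x_0)\cdot e_{x_0}|-C|x-x_0|^{1+\theta}\quad\text{in }B_{r_0}(x_0).
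\end{equation}
Moreover $\Sigma_2\cap B_{r_0}(x_0)$ lies in one graph of $C^{1,\theta}$ norm at most $C$.
\item[(iii)] $\dim_{\mathcal H}\Sigma_0\le n-1-\delta_*$. If $\beta=0$, then $\dim_{\mathcal H}\Sigma_0\le n-2$.
\item[(iv)] $\Gamma$ is $(n-1)$-rectifiable, and $\mathcal H^{n-1}(\Gamma\cap B_r(x_0))\le Cr^{n-1}$ for $r\le r_0$.
\end{enumerate}
\end{theorem}

By \eqref{cusp}, the entire zero set near a two-plane point is confined to a cusp around a hyperplane. The universal constants in (ii) come from the following rigidity theorem.

\begin{theorem}\label{rigid}
Let $u$ be a solution in $\R^n$ with $f$ constant and $u\le C(1+|x|)^\gamma$. If $x_0\in\Sigma_2$, then $u=K^\gamma|(x-x_0)\cdot e|^\gamma$ for some unit vector $e$.
\end{theorem}

For the limiting solutions of \cite{T}, the picture is the following.

\begin{corollary}\label{cor}
Let $u$ be a bounded, locally uniform limit of positive solutions of \eqref{eq}. Then $u$ is a solution and $\{u=0\}=\Sigma_2\cup\Sigma_0$. In particular the zero set is $(n-1)$-rectifiable with locally finite measure. In $B_{1/2}$ it is covered by finitely many $C^{1,\theta}$ hypersurfaces and a set of dimension at most $n-1-\delta_*$.
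\end{corollary}

Two examples show the limits of Theorem \ref{main}. Let $\zeta(x')\ge0$ be smooth with small $C^3$ norm. Then $w=(|x_n|-\zeta(x'))_+$ gives a solution with Lipschitz $f$ and $\Sigma_2=\{\zeta=0\}\times\{0\}$. So $\Sigma_2$ can be any closed subset of a hyperplane, and $\Gamma$ need not be a manifold almost everywhere. Next, $w=(x_1^2+x_2^2)^{1/2}$ gives a solution with constant $f$ and $\dim\Sigma_0=n-2$. We do not know whether $\dim\Sigma_0\le n-2$ for $\beta>0$, and our $\delta_*$ is not explicit.

\section{Universal estimates}\label{s3}

Put $s=a(2+\beta)=(1-\alpha)\gamma\in(0,2)$. The function $w$ is a viscosity solution of
\begin{equation}\label{weq}
|Dw|^\beta\big(w\A w+a|Dw|^2\big)=ag\quad\text{in }\{w>0\}.
\end{equation}
We use the interior estimate of \cite{IS} (for $p=2$) and \cite{AR}: a bounded viscosity solution of $|Du|^\beta\A u=F$, with $F$ bounded and continuous, is locally $C^{1,\theta_0}$, with bounds in terms of $\|u\|_\infty$ and $\|F\|_\infty$. Hence $w$ is $C^1$ in $\{w>0\}$. By Schauder theory it is $C^2$ where also $Dw\ne0$, and there
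\begin{equation}\label{heq}
w\A w=h(x,|Dw|),\qquad h(x,t)=a\big(g(x)t^{-\beta}-t^2\big).
\end{equation}
When $g=1$ we have $h(1)=0$ and $h'(1)=-s$.

\begin{proposition}\label{grad}
In $B_{3/4}$ the function $w$ is Lipschitz with a universal constant $L$. There are universal $C$ and $\theta\in(0,\sigma]$ such that
$$
|Dw|\le K+Cw^\theta\quad\text{in }\{w>0\}\cap B_{3/4}.
$$
\end{proposition}

\begin{proof}
For $\varsigma>0$ let $\varphi$ solve $(\varphi')^{2+\beta}=\gamma^{2+\beta}\varphi^{1-\alpha}+\varsigma$ with $\varphi(0)=0$, and put $z=\varphi^{-1}(u)$. Then $z\le w$, and $z\to w$ as $\varsigma\to0$. Since $\varphi'(0)>0$, we have $Dz=0$ on $\{z=0\}$. From $(\varphi')^\beta\varphi''=a\gamma^{1+\beta}\varphi^{-\alpha}$ we get, wherever $Dz\ne0$,
$$
\A z=-k(z)H(x,|Dz|),\qquad k=\varphi''/\varphi',\qquad H(x,t)=t^2-g(x)t^{-\beta}.
$$
As $\varphi$ is convex and $\varphi''$ decreases, $k(t)\le1/t$ and $t^\alpha k(t)$ is nonincreasing. Also $k(t)\to a/t$ locally uniformly in $(0,\infty)$ as $\varsigma\to0$.

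\medskip\noindent{\it Step 1: a two-point inequality.} Write $m=(x+y)/2$, $t=|x-y|$ and $e=(x-y)/t$. Suppose that $z(x)-z(y)-Z(m,t)$ has a positive interior maximum with $t>0$. Assume that there $Z\ge0$, $Z_t>0$ and $\vartheta:=|D_mZ|/Z_t\le1$. The gradients of $z$ at $x$ and $y$ are $Z_te\pm\frac12D_mZ\ne0$. So $z$ is positive and $C^2$ near both points.

For vectors $\xi,\xi'$ put $\bar\xi=(\xi+\xi')/2$ and $d=\xi-\xi'$, and let $d^\perp$ be the part of $d$ orthogonal to $e$. Maximality gives
$$
z_{\xi\xi}(x)-z_{\xi'\xi'}(y)\le D_m^2Z[\bar\xi,\bar\xi]+2(D_mZ_t\cdot\bar\xi)(d\cdot e)+Z_{tt}(d\cdot e)^2+\frac{Z_t}{t}|d^\perp|^2.
$$
The directions $\nu_x,\nu_y$ of the two gradients are within $C\vartheta$ of $e$. Complete them to orthonormal bases by vectors with $|\tau^i_x-\tau^i_y|\le C\vartheta$. Add the inequality for $(\nu_x,-\nu_y)$ to $\lambda$ times those for $(\tau_x^i,\tau_y^i)$. This bounds $\A z(x)-\A z(y)$ from above.

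For a lower bound, we use subscripts for values at $x$ and $y$. The monotonicity of $t^\alpha k$ gives $k_y-k_x\ge\alpha k_x(z_x-z_y)/z_x\ge\alpha k_xZ/z_x$. So if $H_y\ge0$, then for some $c_1\in[1,C]$,
\begin{equation}\label{twopoint}
k_x\Big(\frac{\alpha ZH_y}{z_x}-|H_x-H_y|\Big)\le C\Big(|D_m^2Z|+\vartheta|D_mZ_t|+\frac{\vartheta^2Z_t}{t}\Big)+c_1Z_{tt}.
\end{equation}

\noindent{\it Step 2: the Lipschitz bound.} Take $Z=L\omega(t)+N|m-x_0|^2$ on the set $|m-x_0|,t\le1/20$. Here $N=400\|w\|_\infty$, and $\omega$ is either $t^{1/2}$ or $t-\frac14t^{1+\sigma}$. For large $L$, a positive maximum is interior. At such a point $H_y\ge cZ_t^2$, $z_x\ge Lt/2$, and
$$
|H_x-H_y|\le CZ_tN|m-x_0|+Ct^\sigma.
$$
By Young's inequality, the left side of \eqref{twopoint} is at least $-CNk_xz_x-Ck_xt^\sigma\ge-Ct^{\sigma-1}$. Therefore
$$
-L\omega''(t)\le Ct^{\sigma-1}+C|m-x_0|^2/t.
$$
For $\omega=t^{1/2}$ and $x_0\in B_{9/10}$, this is impossible when $L$ is large. That gives a $C^{0,1/2}$ bound for $z$. For the second $\omega$ and $x_0\in B_{17/20}$, this bound yields $N|m-x_0|^2\le Ct^{1/2}$, and we again get a contradiction for large $L$. So $z$ is $L$-Lipschitz in $B_{17/20}$, uniformly in $\varsigma$, and so is $w$.

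\medskip\noindent{\it Step 3: the sharp bound.} Fix $x_0\in B_{3/4}$. Let $\theta\le\sigma$ be small, let $\Lambda$ be large, and define $\rho_0\le1/20$ by $\Lambda\rho_0^\theta=2L$. We may assume $0<w(x_0)<\rho_0$. On the set $\rho\le\rho_0$ take
$$
Z=K(x_0)t+\Lambda t\rho^\theta-\tfrac14\Lambda t^{1+\theta},\qquad\rho^2=w(x_0)^2+|m-x_0|^2+t^2.
$$
Since $Z\ge Lt$ when $\rho=\rho_0$, a positive maximum is interior. In what follows $c$ and $C$ do not depend on $\theta$ or $\Lambda$. At the maximum $|D_mZ|\le\theta\Lambda t\rho^{\theta-1}$, and both gradients have length between $K(x_0)+\Lambda\rho^\theta/4$ and $C$. So for large $\Lambda$,
$$
H_y\ge c\Lambda\rho^\theta,\qquad|H_x-H_y|\le C\theta\Lambda t\rho^{\theta-1}+Ct^\sigma.
$$
Also $ct\le Z\le z_x\le C\rho$. Hence $c/\rho\le k_x\le C/t$ once $\varsigma$ is small. For small $\theta$, using $\Lambda\rho^\theta\le2L$, inequality \eqref{twopoint} becomes
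$$
c\Lambda t\rho^{\theta-2}-Ct^{\sigma-1}\le C\theta\Lambda t\rho^{\theta-2}-\tfrac14\theta\Lambda t^{\theta-1}.
$$
This is false if we first choose $\theta$ small and then $\Lambda$ large. Thus $z(x)-z(y)\le Z$. Let $\varsigma\to0$, take $m=x_0$, and let $t\to0$.
\end{proof}

\begin{lemma}\label{nondeg}
Let $v\ge0$ be a Lipschitz solution of \eqref{weq}.
\begin{enumerate}
\item[(a)] If $y\in\overline{\{v>0\}}$ and $B_r(y)$ lies in the domain, then $\sup_{B_r(y)}v\ge cr$.
\item[(b)] If $y\in\partial\{v>0\}$ and $v(x)\le(q\cdot(x-y))_++o(|x-y|)$, then $|q|\ge K(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $v(y)>0$. If $v\le cr$ in $B_r(y)$, then $v-c|x-y|^2/r$ has a positive interior maximum. There \eqref{weq} gives $Cc^{2+\beta}\ge ag$, which is false for small $c$.

(b) After a rotation, a limit of $v(y+rx)/r$ is a global solution $v_0\le|q|(x_n)_+$ with constant $g=g(y)$. It is nonzero by (a). Let $\Lambda=\sup_{x_n>0}v_0/x_n\in(0,|q|]$. Translate and rescale along a maximizing sequence. In the limit we get a solution touched from above by $\Lambda x_n$ at $e_n$. Then \eqref{weq} gives $\Lambda\ge K(y)$.
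\end{proof}

\begin{definition}
For small $\delta\ge0$, $\Sol(\delta)$ is the class of Lipschitz functions $v\ge0$ in $B_2$ that solve \eqref{weq} for some $g$ and satisfy
$$
0\in\partial\{v>0\},\qquad g(0)=1,\qquad[g]_{C^{0,\theta}}\le\delta,\qquad|Dv(x)|\le1+\delta|x|^\theta.
$$
A \emph{global solution} is a $1$-Lipschitz function $v\ge0$ in $\R^n$ that solves \eqref{weq} with $g=1$.
\end{definition}

We write $v_r(x)=v(rx)/r$. If $v\in\Sol(\delta)$ and $r\le1$, then $v_r\in\Sol(\delta r^\theta)$. By Proposition \ref{grad},
\begin{equation}\label{inclass}
w_{x_0,r}\in\Sol(Cr^\theta)\quad\text{for }x_0\in\Gamma\cap B_{2/3}\text{ and }r\le r_0.
\end{equation}
Here $r_0$ is a universal radius, which we decrease as needed.

The class $\Sol(\delta)$ is compact under uniform convergence, by Lemma \ref{nondeg}(a) and the stability of viscosity solutions. If $v_j\to v$, the convergence is $C^1_{\rm loc}$ in $\{v>0\}$. By Lemma \ref{nondeg}(a), $v_j$ eventually vanishes on compact subsets of the interior of $\{v=0\}$, and $\partial\{v>0\}$ is porous. Hence $Dv_j\to Dv$ almost everywhere. Limits of $w_{x_0,r}$ with $r\to0$ are global solutions, even if $w$ and $x_0$ vary.

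\section{Regularity along the one-sided free boundary}\label{s4}

Write $x=(x',x_n)$ and $B_1^+=B_1\cap\{x_n>0\}$, and put
$$
\Lin=\lambda\Delta_{x'}+\partial_{nn}+\frac{s}{x_n}\partial_n.
$$
The next lemma is used both here and in Section \ref{s5}. For a quadratic form $Q$ we put $\|Q\|=\sup_{B_1}|Q|$.

\begin{lemma}\label{lin}
Let $\eps_j\to0$, and let $v_j\in\Sol(\delta_j)$ with $\delta_j=o(\eps_j)$. Let $\ell_j=x_n-Q_j(x')$, where $Q_j$ is a harmonic quadratic form with $\|Q_j\|\le\eps_j^{2/3}$. Assume that $\phi_j:=(v_j-\ell_j)/\eps_j\ge-1$ in $B_1$. Then $v_j\to x_n$ in $B_1^+$. A subsequence of $\phi_j$ converges in $C^1_{\rm loc}(B_1^+)$ to a solution of $\Lin\phi=0$ with $\partial_n\phi\le0$. Moreover, uniformly for $t\ge0$ and $x,x+te_n\in B_1$,
\begin{equation}\label{mono}
\phi_j(x)\ge\phi_j(x+te_n)-o(1).
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_n\phi_j\le\delta_j/\eps_j$, which gives \eqref{mono}.

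Any limit $v$ of $v_j$ is $1$-Lipschitz, with $v\ge x_n$ and $v(0)=0$. So $v(te_n)=t$ for $t>0$. Near a point of $B_1^+$ where $v=x_n$, \eqref{heq} is a linear homogeneous elliptic equation for $v-x_n$. By the strong maximum principle $v=x_n$ in $B_1^+$. Hence $Dv_j\to e_n$ locally uniformly in $B_1^+$.

On compact subsets of $B_1^+$ we have $|D\ell_j|=1+O(\eps_j^{4/3})$, and therefore
$$
h(x,|Dv_j|)=\eps_j\big(-se_n+o(1)\big)\cdot D\phi_j+o(\eps_j).
$$
Since $Q_j$ is harmonic and independent of $x_n$,
$$
\big|\tr\big(A(Dv_j)D^2Q_j\big)\big|\le C\eps_j^{2/3}|D_{x'}v_j|^2\le o(\eps_j)\big(1+|D\phi_j|\big).
$$
So $\phi_j$ solves a linear equation whose coefficients converge locally uniformly to those of $\Lin$, with right side $o(1)$. Also $\phi_j\ge-1$, and $\phi_j(e_n/2)\le o(1)$ by \eqref{mono}. Harnack's inequality and the $W^{2,q}$ estimates complete the proof.
\end{proof}

\begin{proposition}\label{oneside}
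There is a universal $\bar\eps>0$ with the following property. If $v\in\Sol(\bar\eps)$ and $|v-(x_n)_+|\le\bar\eps$ in $B_1$, then for some unit vector $e$,
$$
(x\cdot e-Cr^{1+\theta})_+\le v\le(x\cdot e+Cr^{1+\theta})_+\quad\text{in }B_r,\ \text{for all }r\le1/2.
$$
\end{proposition}

\begin{proof}
Consider the condition
\begin{equation}\label{flat1}
(x\cdot e-\eps)_+\le v\le(x\cdot e+\eps)_+\quad\text{in }B_1.
\end{equation}
By Lemma \ref{nondeg}(a), $v_{1/2}$ satisfies it with $\eps=C\bar\eps$. We claim that there are $\kappa,\eta>0$ such that, if $v\in\Sol(\eta\eps)$ satisfies \eqref{flat1} with $\eps\le\eta$, then $v_\kappa$ satisfies \eqref{flat1} with $\kappa^\theta\eps$ and a direction within $C\eps$ of $e$. The proposition follows by iteration.

Suppose the claim fails along a sequence with $\eta_j\to0$ and $e=e_n$. Apply Lemma \ref{lin} with $Q_j=0$. On $B_1\cap\{x_n\ge0\}$, let $\phi_*$ be the lower relaxed limit of $\phi_j$. Let $\phi^*$ be the upper relaxed limit of $\phi_j$ restricted to $\overline{\{v_j>0\}}$. Then $-1\le\phi_*\le\phi^*\le1$, and both functions equal $\phi$ in $B_1^+$.

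\medskip\noindent{\it Step 1: the boundary condition.} Let $\chi$ be smooth and put $\mathcal M\chi=x_n\Lin\chi$, which equals $s\chi_n$ on $\{x_n=0\}$. We show that $\phi^*-\chi$ has no local maximum where $\mathcal M\chi<0$, and that $\phi_*-\chi$ has no local minimum where $\mathcal M\chi>0$.

Only points with $x_n=0$ need attention. For $\phi_*$ the assertion follows from \eqref{mono}. For $\phi^*$ we may assume that the maximum is strict. Then $\phi_j-\chi$ has a local maximum relative to $\overline{\{v_j>0\}}$ at a point $x_j$ converging to it. As $\chi_n<0$, the vector $q_j=e_n+\eps_jD\chi(x_j)$ has length at most $1-c\eps_j$. By Lemma \ref{nondeg}(b), $v_j(x_j)>0$. Then \eqref{heq} gives
$$
c\eps_j\le h(x_j,|q_j|)\le C\eps_jv_j(x_j)=o(\eps_j),
$$
which is absurd.

\medskip\noindent{\it Step 2: continuity.} Let $b=\tau^2+\tau x_n+\lambda nx_n^2-|x'|^2$. Then $\mathcal Mb>0$ for $x_n\ge0$. For small $\tau$, $b\le0$ on the lateral boundary of the cylinder $\{|x'|\le1/2,\ 0\le x_n\le\tau\}$, and $b\le1$ on its top.

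Let $M=\sup\phi^*$ and $M'=\inf\phi_*$. By the interior Harnack inequality, one of $M-\phi$ and $\phi-M'$ is at least $c(M-M')$ on the top of the cylinder. By Step 1, the corresponding one of $M-\phi^*$ and $\phi_*-M'$ is at least $c(M-M')b$ in the cylinder. So $\sup\phi^*-\inf\phi_*$ decreases by a fixed factor in $B_{\tau/2}$. We repeat this at all scales and all boundary points. It follows that $\phi^*=\phi_*=\phi$ is continuous up to $\{x_n=0\}$. Since $\phi_j(0)=0$, we have $\phi(0)=0$.

\medskip\noindent{\it Step 3: regularity.} The operator $\Lin$ acts on polynomials that are even in $x_n$, and it obeys the maximum principle on smooth even functions. So $\Pi\mapsto\Lin((\frac9{16}-|x|^2)\Pi)$ is injective, hence bijective, on even polynomials of degree at most $d$. Thus even polynomial data on $\partial B_{3/4}$ have even polynomial solutions $\Pi$. Applying Step 1 to $\Pi\pm\tau x_n$ and letting $\tau\to0$, we see that $\phi$ is a uniform limit of such solutions in $B_{3/4}^+$.

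For a radial cutoff $\zeta$ and large $C$ we have $\Lin(\zeta^2|D_{x'}\Pi|^2+C\Pi^2)\ge0$. Tangential derivatives commute with $\Lin$, so $|D_{x'}\Pi|+|D^2_{x'}\Pi|\le C$ in $B_{1/2}$. Integrating $(x_n^s\Pi_n)_n=-\lambda x_n^s\Delta_{x'}\Pi$ gives $|\Pi_n|\le Cx_n$. Hence $|\phi-\xi\cdot x'|\le C|x|^2$ for some $|\xi|\le C$.

For large $j$ we conclude that
$$
(x_n+\eps_j\xi\cdot x'-2C\kappa^2\eps_j)_+\le v_j\le(x_n+\eps_j\xi\cdot x'+2C\kappa^2\eps_j)_+\quad\text{in }B_\kappa.
$$
This is a contradiction if $\kappa$ was fixed so that $3C\kappa\le\kappa^\theta$.
\end{proof}

If $x_0\in\Reg$, then by \eqref{inclass} the proposition applies, at one common scale, at all points of $\Gamma$ near $x_0$. As in \cite{D}, this proves Theorem \ref{main}(i). It also shows that, along a convergent sequence of rescalings or of global solutions, a limit of non-regular free boundary points is not regular.

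\section{Regularity along the two-sided free boundary}\label{s5}

We begin with the instability of the two-plane solution: a solution lying strictly above it must be a definite amount above it. This is false for $\alpha=0$, where one can add constants to $u$.

\begin{lemma}\label{overlap}
There are $T,\bar m>0$, depending only on $n,p,\alpha,\beta$, with the following property. Let $0<m_0\le\bar m$ and $\ell=x_n-Q(x')$, where $|DQ|+|D^2Q|\le\bar m$ for $|x'|^2\le m_0$. Suppose that $v$ solves \eqref{weq}, with $|g-1|\le\bar m$, near the lens
$$
D_{m_0}=\big\{|\ell|\le T(m_0-|x'|^2)\big\},
$$
and that $v>|\ell|$ on $D_{m_0}$. Then $v(0,Q(0))>m_0$.
\end{lemma}

\begin{proof}
Let $b=1/(2+\beta)$ and $s_0=1/(1-b)>1$. Differentiation shows that
$$
\int_1^R(1-y^{-s_0})^{-b}\,dy=R(1-R^{-s_0})^{1-b}=R-o(1)\quad\text{as }R\to\infty.
$$
Since $\alpha>0$, we have $s<s_0$. Replacing $s_0$ by $s$ therefore strictly increases the integrand. So we can fix a large $R$, and then a small $\tau>0$, such that
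$$
T:=\int_1^R(1+\tau-y^{-s})^{-b}\,dy>R.
$$
Let $\Theta$ solve $\Theta'=(1+\tau-\Theta^{-s})^b$ with $\Theta(0)=1$. It is smooth on $[0,T]$, and
$$
\Theta'\ge\tau^b,\qquad\Theta(T)=R<T,\qquad(\Theta')^\beta\big(\Theta\Theta''+a(\Theta')^2\big)=a(1+\tau).
$$

For $0<m_1\le m_0$ put $m=m_1-|x'|^2$ and $V=m\,\Theta(|\ell|/m)$ on $D_{m_1}$, with $V=0$ where $m=0$. Where $\ell\ne0$,
$$
DV=\pm\Theta'e_n+O(\sqrt{\bar m}),\qquad VD^2V=\Theta\Theta''\,e_n\otimes e_n+O(\sqrt{\bar m}).
$$
So for small $\bar m$, $V$ is a strict subsolution of \eqref{weq} there.

For tiny $m_1$ we have $V<v$ on $D_{m_1}$. Increase $m_1$ and consider a first contact point. It is not on $\partial D_{m_1}$, where $V=Rm\le|\ell|<v$. It is not on $\{\ell=0\}$, where $V$ has a convex corner while $v$ is $C^1$. It is nowhere else, because $V$ is a strict subsolution. Hence $V<v$ for $m_1=m_0$.
\end{proof}

We say that $v$ is \emph{$\eps$-flat} if
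$$
v\ge|\ell|-\eps\quad\text{in }B_1,\qquad\ell=x\cdot e-Q(x),
$$
where $|e|=1$ and $Q$ is a harmonic quadratic form with $\partial_eQ=0$ and $\|Q\|\le\eps^{2/3}$. Let $\E(v)$ be the infimum of such $\eps$. It is continuous under uniform convergence, and $\E(v_r)\le\E(v)/r$ for $r\le1$. We measure the gap between the two halves of $v$ by
$$
W(v)=1-\max_{|e|=1}\big(v(e/2)+v(-e/2)\big)\le1.
$$

\begin{lemma}\label{step}
There are universal $\kappa,\eta_0\in(0,1/4)$, and for each $\eta>0$ a number $\eps_\eta\in(0,\eta_0]$, such that the following hold for every $\eps$-flat $v\in\Sol(\delta)$.
\begin{enumerate}
\item[(a)] If $\eps\le\eta_0$ and $\delta\le\eta_0\eps$, then $v\le|\ell|+2\eps$ in $B_{3/4}\cap\{|x\cdot e|\ge1/8\}$.
\item[(b)] If in addition $W(v)\le\eta_0\eps$, then $v_\kappa$ is $\kappa^{4/3}\eps$-flat.
\item[(c)] If $\eps\le\eps_\eta$ and $\delta\le\eps_\eta\eps$, then $W(v_\kappa)\ge2W(v)-\eta\eps$.
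\end{enumerate}
\end{lemma}

\begin{proof}
We argue by compactness, with a small $\kappa$ fixed below. Let $v_j\in\Sol(o(\eps_j))$ be $\eps_j$-flat with $e=e_n$ and $\eps_j\to0$. Apply Lemma \ref{lin} to $v_j$ and to its reflection in $\{x_n=0\}$. Then $v_j\to|x_n|$, and
$$
\eps_j^{-1}(v_j\mp\ell_j)(x',\pm t)\to\phi^\pm(x',t)\quad\text{locally uniformly in }B_1^+.
$$
Here $\Lin\phi^\pm=0$, $\phi^\pm\ge-1$ and $\partial_t\phi^\pm\le0$. Put $\psi=-(\phi^++\phi^-)$.

\medskip\noindent{\it Step 1: $\psi\ge0$.} Suppose that $\psi(x_0',t_0)<0$. Then there are constants with $c^++c^->0$ such that $\phi^\pm(x',t_0)>c^\pm$ for $|x'-x_0'|\le\rho$. By \eqref{mono}, in the cylinder $\{|x'-x_0'|\le\rho,\ |x_n|\le t_0\}$ and for large $j$,
$$
v_j\ge\max\{\ell_j+\eps_jc^+,\,-\ell_j+\eps_jc^-\}>\Big|\ell_j+\eps_j\frac{c^+-c^-}2\Big|.
$$
Apply Lemma \ref{overlap} centered at $x_0'$, with a small $m_0$ independent of $j$. It gives $v_j>m_0$ at points converging to $(x_0',0)$. This contradicts $v_j\to|x_n|$.

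Hence $\psi\ge0$. It follows that $|\phi^\pm|\le1$, which proves (a).

\medskip\noindent{\it Step 2: the gap grows.} Fix $r\in\{\kappa,1\}$. The maximizers in the definition of $W((v_j)_r)$ converge to $\pm e_n$. Since $Q_j$ is even, $\ell_j(te)-\ell_j(-te)=2t\,e\cdot e_n$, which is largest at $e=e_n$. Therefore
\begin{equation}\label{Wlim}
\eps_j^{-1}W((v_j)_r)\to r^{-1}\psi(0,r/2).
\end{equation}
For small $t_1$, the function $t^{1-s/2}-16t_1^{1-s/2}|x'|^2$ is a subsolution of $\Lin$ in $\{|x'|<1/4,\ 0<t<t_1\}$. It is nonpositive on the bottom and on the lateral boundary. On the top, $\psi\ge c\psi(0,1/2)$ by Harnack's inequality. Since $\psi\ge0$, the maximum principle gives
$$
\psi(0,t)\ge ct^{1-s/2}\psi(0,1/2)\quad\text{for }t\le t_1.
$$
For small $\kappa$ we obtain $\kappa^{-1}\psi(0,\kappa/2)\ge2\psi(0,1/2)$. Together with \eqref{Wlim} this proves (c).

\medskip\noindent{\it Step 3: improvement when there is no gap.} Suppose that $W(v_j)\le o(\eps_j)$. Then $\psi(0,1/2)=0$, so $\psi\equiv0$. Both $\phi^+$ and $\phi^-=-\phi^+$ are nonincreasing in $t$. Hence $\phi^+=G(x')$, where $G$ is harmonic and $|G|\le1$. By \eqref{mono},
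$$
v_j\ge|\ell_j+\eps_jG|-o(\eps_j)\quad\text{in }B_{1/2}.
$$
In particular $G(0)=0$. Write $G=\xi\cdot x'+Q'(x')+O(|x'|^3)$, where $Q'$ is a harmonic quadratic form.

Take as new direction the unit vector along $e_n+\eps_j\xi$. Take as new form $\kappa(Q_j-\eps_jQ')$, rotated so as to be invariant in that direction. The rotation and the normalization cost $O(\eps_j^{5/3})$. For $(v_j)_\kappa$, the resulting error is at most $C\kappa^2\eps_j+o(\eps_j)$, and the form has norm at most $2\kappa\eps_j^{2/3}$. If $\kappa$ is small, these are less than $\kappa^{4/3}\eps_j$ and $(\kappa^{4/3}\eps_j)^{2/3}$ respectively. This proves (b).
\end{proof}

From now on $\eta_1=\kappa\eta_0$, and $\eps_0$ is the number $\eps_\eta$ for $\eta=\eta_1/2$.

\begin{proposition}\label{decay}
Let $v\in\Sol(\delta)$ with $\delta\le\eps_0^2$, and assume that $\E(v_r)\le\eps_0$ for all $r\le1$. Then $v$ has a unique blow-up $|x\cdot e|$ at the origin, and
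\begin{equation}\label{lower}
v(x)\ge|x\cdot e|-C|x|^{1+2\theta/3}\quad\text{in }B_1.
\end{equation}
If $\delta=0$, then also $W(v_{\kappa^k})\le\kappa^{4k/3}$ for all $k\ge0$.
\end{proposition}

\begin{proof}
Let $\Lambda=\kappa^\theta$ if $\delta>0$, and $\Lambda=\kappa^{4/3}$ if $\delta=0$. Put
$$
\eps_k=\max\{\E(v_{\kappa^k}),\eps_0\Lambda^k\}\le\eps_0,\qquad W_k=W(v_{\kappa^k}).
$$
All parts of Lemma \ref{step} apply to $v_{\kappa^k}$ with $\eps=\eps_k$. Thus
\begin{equation}\label{dyn}
W_{k+1}\ge2W_k-\tfrac12\eta_1\eps_k,\qquad\eps_{k+1}\le\begin{cases}\Lambda\eps_k&\text{if }W_k\le\eta_0\eps_k,\\ \eps_k/\kappa&\text{always.}\end{cases}
\end{equation}
Suppose that $W_k\ge\eta_1\eps_k$ for some $k$. Then $W_{k+1}\ge\frac32W_k$. If $W_k\le\eta_0\eps_k$, then $W_{k+1}\ge\eta_1\eps_k\ge\eta_1\eps_{k+1}$. Otherwise $W_{k+1}\ge\eta_0\eps_k\ge\eta_1\eps_{k+1}$. So the inequality $W_k\ge\eta_1\eps_k$ propagates, and $W_k\to\infty$. This is impossible.

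Hence $W_k<\eta_1\eps_k$ for every $k$, and \eqref{dyn} gives $\eps_k=\eps_0\Lambda^k$. This proves the bound on $W_k$. It also gives unit vectors $e_r$ with $v_r\ge|x\cdot e_r|-Cr^{2\theta/3}$ in $B_1$.

To compare these directions, suppose that $\tilde v\in\Sol(\eta_0\eps)$ with $\eps\le\eta_0$. We claim that
\begin{equation}\label{angle}
\tilde v\ge\max\{|x\cdot e|,|x\cdot e'|\}-\eps\ \text{ in }B_1\quad\Longrightarrow\quad\min_\pm|e\pm e'|\le C\eps.
\end{equation}
Indeed, write $\pm e'=e\cos\vartheta+\xi\sin\vartheta$, with $\xi\perp e$ a unit vector and $0\le\vartheta\le\pi/2$. Lemma \ref{step}(a) at the point $e/8+\xi/2$ gives $\frac18\cos\vartheta+\frac12\sin\vartheta\le\frac18+3\eps$. Hence $\sin\vartheta\le8\eps$.

By \eqref{angle}, the vectors $e_r$ converge up to sign to some $e$, at the rate $r^{2\theta/3}$. This proves \eqref{lower}. Every blow-up is then at least $|x\cdot e|$. It equals $|x\cdot e|$ by the strong maximum principle, as in Lemma \ref{lin}.
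\end{proof}

The exponent $4/3$ is the reason for including $Q$ in the definition of flatness. We now show that in a nontrivial global solution the gap cannot close that fast.

\begin{proposition}\label{liouville}
Let $v$ be a global solution with $0\in\partial\{v>0\}$ and $\E(v_r)\le\eps_0$ for all small $r$. Then $v=|x\cdot e|$ for some $e$.
\end{proposition}

\begin{proof}
After a dilation and a rotation, Proposition \ref{decay} gives $v_r\to|x_n|$ and $W(v_{\kappa^k})\le\kappa^{4k/3}$. The convergence is $C^2_{\rm loc}$ away from $\{x_n=0\}$.

Let $P=1-|Dv|^2\ge0$. Where $v>0$ and $Dv\ne0$, the function $v$ is smooth, and
$$
v\A v=\mathfrak h(P),\qquad\mathfrak h(P)=a\big((1-P)^{-\beta/2}-1+P\big)\ge0,\qquad\mathfrak h'(0)=s/2.
$$
Differentiating this equation in the direction $Dv$ gives
$$
\mathcal NP:=A^{ij}P_{ij}+\Big(\frac{2\mathfrak h'(P)v_l}{v}+A^{ij}_{q_l}v_{ij}\Big)P_l-\frac{2|Dv|^2}{v^2}\frac{\mathfrak h(P)}{P}\,P=-2A^{ij}v_{ki}v_{kj}\le0.
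$$
If $P$ vanishes at a point of $\{v>0\}$, the strong maximum principle shows that $P=0$ on the whole component. Then $D^2v=0$ there. So $v$ is affine on that component, which is therefore a half-space.

Let $b=x_n^{5/4}-\tau|x|^{5/4}$ and $\mathcal C=\{x_n>0,\ b>0\}$. For a small fixed $\tau$,
$$
\Big(\Lin-\frac{s}{x_n^2}\Big)b\ge\Big(\frac14\Big(\frac54+s\Big)-C\tau\Big)x_n^{-3/4}\ge\frac14x_n^{-3/4}\quad\text{in }\mathcal C.
$$
In $\overline{\mathcal C}$, the coefficients of the rescalings of $\mathcal N$ converge to those of $\Lin-s/x_n^2$. So $\mathcal Nb>0$ in $\mathcal C\cap B_\rho$ for some $\rho>0$, and we may assume that $v>0$ and $Dv\ne0$ on its closure minus the origin.

Suppose that $P>0$ on this last set. The maximum principle gives $P\ge cb$ in $\mathcal C\cap B_\rho$. Hence $P\ge c|x|^{5/4}$ near the origin in the cone $\{x_n\ge|x|/2\}$. Integrating along rays, for $e$ near $e_n$ and small $t$ we get
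$$
v(te)\le t-ct^{9/4},\qquad v(-te)\le t.
$$
The maximizers in $W(v_r)$ tend to $\pm e_n$. So $W(v_r)\ge cr^{5/4}$ for small $r$, which contradicts $W(v_{\kappa^k})\le\kappa^{4k/3}$.

Thus $P$ vanishes somewhere in $\overline{\mathcal C\cap B_\rho}\setminus\{0\}$, and $v=x_n$ in $\{x_n>0\}$. The same argument applies in $\{x_n<0\}$.
\end{proof}

\begin{proposition}\label{persist}
There are universal $\eps_1,r_0>0$ with the following property. If $x_0\in\Gamma\cap B_{2/3}$ and $\E(w_{x_0,r})\le\eps_1$ for some $r\le r_0$, then $\E(w_{x_0,t})\le\eps_0$ for all $t\in[r,r_0]$.
\end{proposition}

\begin{proof}
Otherwise there are solutions $w^j$, free boundary points $x_j$ and radii $r_j<t_j\to0$ such that $\E_j(t):=\E(w^j_{x_j,t})$ satisfies $\E_j(r_j)\to0$ and $\E_j(t_j)>\eps_0$. Taking $t_j$ almost minimal, we may assume that $\E_j(t)\le\eps_0$ for $r_j\le t\le t_j/2$.

Along a subsequence, $r_j/t_j\to r_*$, and $w^j_{x_j,t_j}$ converges to a global solution $v$ with $\E(v)\ge\eps_0$. If $r_*=0$, then $\E(v_r)\le\eps_0$ for $r\le1/2$. If $r_*>0$, then $\E(v_r)=0$ for $r\le r_*$. In both cases Proposition \ref{liouville} gives $v=|x\cdot e|$. So $\E(v)=0$, a contradiction.
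\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Decrease $r_0$ so that the constant in \eqref{inclass} is at most $\eps_0^2$. By Propositions \ref{decay} and \ref{persist}, the following are equivalent for $x_0\in\Gamma\cap B_{2/3}$:
\begin{equation}\label{equiv}
x_0\in\Sigma_2;\qquad\liminf_{r\to0}\E(w_{x_0,r})<\eps_1;\qquad\sup_{r\le r_0}\E(w_{x_0,r})\le\eps_0.
\end{equation}
The last condition is closed. It gives uniqueness of the blow-up and \eqref{cusp}, with exponent $\theta'=2\theta/3$.

Let $x_0,y_0\in\Sigma_2$ be at a small distance $r$. Then \eqref{cusp} gives $|(x_0-y_0)\cdot e_{y_0}|\le Cr^{1+\theta'}$. Hence
$$
w_{x_0,r}\ge\max\{|x\cdot e_{x_0}|,|x\cdot e_{y_0}|\}-Cr^{\theta'}\quad\text{in }B_1.
$$
By \eqref{angle}, $\min_\pm|e_{x_0}\pm e_{y_0}|\le Cr^{\theta'}$. After decreasing $r_0$, Whitney's extension theorem provides the required graph. The exponent in Theorem \ref{main} is $\theta'$.
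\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Apply Proposition \ref{grad} to $w(Rx)/R$ and let $R\to\infty$. This gives $|Dw|\le K$, so $w_{x_0,1}$ is a global solution. Now use \eqref{equiv} and Proposition \ref{liouville}.
\end{proof}

\section{Size of the free boundary}\label{s6}

Define a measure that detects the failure of equality in the gradient bound:
$$
d\nu=\frac{|Dw|^p\,(K^2-|Dw|^2)_+}{w}\,\chi_{\{w>0\}}\,dx.
$$

\begin{lemma}\label{riesz}
There are a universal $w_0>0$ and a measure $\mu\ge c\nu$ on $\{w<w_0\}\cap B_{3/4}$ such that
$$
cr^{n-1}\le\mu(B_r(x_0))\le Cr^{n-1}\quad\text{for }x_0\in\Gamma\cap B_{2/3}\text{ and }r\le r_0.
$$
\end{lemma}

\begin{proof}
Let $\tilde w=w+C_1w^{1+\theta}$, and choose $w_0$ with $C_1w_0^\theta\le1$. Where $0<w<w_0$ and $Dw\ne0$,
$$
\A\tilde w=\big(1+C_1(1+\theta)w^\theta\big)\frac hw+C_1\theta(1+\theta)w^{\theta-1}|Dw|^2.
$$
If $|Dw|\le K$, then $h\ge a(K^2-|Dw|^2)$. If $|Dw|\ge K$, then $h\ge-Cw^\theta$ by Proposition \ref{grad}. So for large $C_1$ we have $\A\tilde w\ge a(K^2-|Dw|^2)_+/w$.

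A test function with nonzero gradient can touch $\tilde w$ from above only where $w>0$ and $Dw\ne0$. Thus $\tilde w$ is a viscosity subsolution of the $p$-Laplace equation in $\{w<w_0\}$. By the equivalence of viscosity and weak subsolutions \cite{JLM}, $\mu=\Delta_p\tilde w$ is a nonnegative measure. The computation above gives $\mu\ge c\nu$. The upper bound follows by testing with a cutoff, since $\tilde w$ is Lipschitz.

If the lower bound failed, we would find rescalings with $r\to0$ whose normalized measures tend to zero in $B_1$. Their gradients converge almost everywhere, so the limit $v$ would be $p$-harmonic in $B_1$. As $v\ge0$ and $v(0)=0$, Harnack's inequality would give $v\equiv0$. This contradicts Lemma \ref{nondeg}(a).
\end{proof}

By the lemma, a $t$-separated subset of $\Gamma\cap B_r(x_0)$ has at most $C(r/t)^{n-1}$ points. This gives the measure bound in Theorem \ref{main}(iv). Rectifiability follows from (i), (ii) and (iii), so it remains to prove (iii).

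\begin{lemma}\label{tri}
There is a universal $\tau>0$ such that, for $x_0\in\Gamma\cap B_{2/3}$ and $t\le\tau$, at least one of the following holds:
$$
x_0\in\Reg;\qquad\E(w_{x_0,t})<\eps_1/2;\qquad\nu\big(B_t(x_0)\cap\{w>\tau t\}\big)\ge\tau t^{n-1}.
$$
\end{lemma}

\begin{proof}
Suppose that all three fail along a sequence with $\tau\to0$. The rescalings converge to a global solution $v$ with $|Dv|^p(1-|Dv|^2)=0$ in $\{v>0\}\cap B_1$. Positive constants do not solve \eqref{weq}, so $|Dv|=1$ there.

As in Proposition \ref{liouville}, $v$ is affine on each component of $\{v>0\}$ that meets $B_1$, and these components are half-spaces. There are at most two of them. Since $0\in\partial\{v>0\}$, either $v=|x\cdot e|$ in $B_1$, or $v=(x\cdot e)_+$ near the origin. In the first case the second alternative holds far along the sequence. In the second case the first alternative does, by Proposition \ref{oneside}.
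\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
By \eqref{equiv}, every point of $\Sigma_0\cap B_{1/2}$ satisfies the third alternative of Lemma \ref{tri} for all small $t$. So it suffices to bound the dimension of a set $S\subset\Gamma\cap B_{1/2}$ on which that alternative holds for all $t\le t_0$.

Let $N_k$ be the largest cardinality of a $2^{-k}$-separated subset of $S$. Put $a_k=N_k2^{-k(n-1)}$, and let $S_k$ be the $2^{-k}$-neighborhood of $S$. For $k$ large and $j\ge k$, summing over disjoint balls of radius $2^{-j-1}$ gives
$$
ca_j\le\nu\big(S_k\cap\{\tau2^{-j-1}<w<L2^{-j}\}\big).
$$
These sets have bounded overlap as $j$ varies. Also, $S_k$ is covered by $N_k$ balls of radius $2^{1-k}$ centered on $\Gamma$. By Lemma \ref{riesz},
$$
\sum_{j\ge k}a_j\le C\nu(S_k)\le Ca_k.
$$
So the tails of $\sum a_j$ decay geometrically, with a universal ratio $2^{-\delta_*}$. Hence $N_k=O(2^{k(n-1-\delta_*)})$, and $\dim_{\mathcal H}S\le n-1-\delta_*$.

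\medskip

Now let $\beta=0$, so that $p=2$ and $\alpha\gamma<1$. We first check that Weiss's formula applies to our solutions. Fix $t\in(\alpha\gamma,1)$. For $v\in\Sol(\delta)$ with $\delta$ small,
$$
\Delta v^{2-t}=(2-t)v^{-t}\big(a(g-|Dv|^2)+(1-t)|Dv|^2\big)\ge cv^{-t}\quad\text{in }\{v>0\}.
$$
So $v^{2-t}$ is subharmonic, and $\int_{B_{3/2}\cap\{v>0\}}v^{-t}\le C$. Hence $u^{-\alpha}\chi_{\{u>0\}}\in L^q_{\rm loc}$ for some $q>1$, with scale invariant bounds near $\Gamma$.

Test the equation with $\zeta\min\{u/\eps,1\}$, where $\zeta$ is a test function. Since $|Du|^2\le Cu^{1-\alpha}$, the extra term is at most $C\int_{\{0<u<\eps\}\cap\,\mathrm{supp}\,\zeta}u^{-\alpha}$, which tends to zero. So $\Delta u=fu^{-\alpha}\chi_{\{u>0\}}$ in the sense of distributions, and $u\in C^1\cap W^{2,q}_{\rm loc}$.

For $x_0\in\Gamma$ and $U_r(x)=r^{-\gamma}u(x_0+rx)$, put
$$
\Phi(r)=\int_{B_1}\Big(|DU_r|^2+\frac{2f(x_0)}{1-\alpha}U_r^{1-\alpha}\Big)-\gamma\int_{\partial B_1}U_r^2.
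$$
As in \cite{W}, differentiating and integrating by parts gives
$$
r\Phi'(r)=2\int_{\partial B_1}(x\cdot DU_r-\gamma U_r)^2+O(r^\sigma).
$$
Since $\Phi$ is bounded, all blow-ups are homogeneous. The same holds for blow-ups of global solutions.

We finish with Federer's dimension reduction. Call a free boundary point singular if it is not regular, and recall that limits of singular points are singular. Suppose that $\mathcal H^d(\Sigma_0)>0$ for some $d>n-2$. Blow up at a point of $\Sigma_0$ of positive upper $\mathcal H^d_\infty$ density. We obtain a homogeneous global solution that is not of the form $|x\cdot e|$, and whose singular set has positive $\mathcal H^d$ measure.

Suppose that this solution is invariant only along a subspace of dimension at most $n-2$. Then we can blow up again at a density point of its singular set outside that subspace, and we gain one invariant direction. By Theorem \ref{rigid}, the new solution is again not of the form $|x\cdot e|$.

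After finitely many steps we reach a homogeneous global solution of one variable which has a singular point and is not $|x\cdot e|$. But the only nonzero homogeneous global solutions of one variable are $(x\cdot e)_+$ and $|x\cdot e|$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Positive solutions satisfy Definition \ref{def} with $\Gamma=\emptyset$. By Proposition \ref{grad}, applied on small balls, the limit $w=u^{1/\gamma}$ is locally Lipschitz. Since $\gamma>1$, the limit $u$ is a solution. Lemma \ref{nondeg}(a) holds in every ball for positive solutions, and hence for $w$. So $\{u=0\}$ has empty interior. Therefore $\{u=0\}=\Gamma$ and $\Reg=\emptyset$. The remaining assertions follow from Theorem \ref{main}.
\end{proof}

\end{document}
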